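\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}

\begin{document}

\title{Rigidity of the pro-\'etale uniformization}
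\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two non-uniruled smooth projective varieties over $\mbb{C}_p$ have isomorphic pro-finite-\'etale universal covers if and only if, up to finite \'etale covers, they are abelian schemes over a common base with isomorphic fiberwise universal covers. In particular, the perfectoid universal cover of a curve of genus at least two determines its commensurability class. This disproves the uniformization conjecture of Heuer and Hansen. The main step is a criterion on the tangent bundle of a variety, sharp in the non-uniruled case, for every surjection onto it from a pro-finite-\'etale cover of a smooth projective variety to descend to finite level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main results, and context}

Let $C$ be a complete algebraically closed extension of $\mbb{Q}_p$ with residue field $k$. Varieties are integral and defined over $C$, and we use the same letter for a variety, its analytification, and the associated diamond over $C$. The \emph{universal cover} $\wt X$ of a smooth projective variety $X$ is the inverse limit of its pointed connected finite \'etale covers. It is a diamond, and even a perfectoid space when $X$ is an abelian variety or a curve of positive genus \cite{BGH}. For an abelian scheme $A\to S$ we write $A_\infty=\varprojlim_{[N]}A$ for the fiberwise universal cover, which is a group over $S$. If $S$ is smooth and projective, then $\wt A=A_\infty\times_S\wt S$.

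The presentation $X=\wt X/\pi_1(X)$ is a uniformization to the extent that different varieties share the same $\wt X$. This happens trivially for varieties that are \emph{commensurable}, meaning that they have a common finite \'etale cover. For abelian varieties it happens much more often. By a construction of Fontaine, the $p$-adic universal cover of a formal abelian scheme does not see nilpotent thickenings (see \cite[Proposition 2.1]{HMW}), and Heuer proved that the universal cover of an abelian variety is locally constant in moduli \cite[Corollary 1.5]{Heuer}. He conjectured that $\wt X$ is likewise locally constant on the moduli space $\mc{M}_g(C)$ of curves \cite[Conjecture 1.8]{Heuer}, and he records that Hansen suggested this independently. The conjecture would give a $p$-adic counterpart of the Koebe--Poincar\'e theorem for curves of arbitrary reduction.

We prove that, away from uniruled varieties, abelian schemes account for all the isomorphisms between universal covers.

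\begin{theorem}\label{thm.main}
Let $X$ and $Y$ be smooth projective varieties over $C$, with $Y$ not uniruled. Then $\wt X\cong\wt Y$ if and only if there are a smooth projective variety $S$ and abelian schemes $A'$ and $A$ over $S$ such that
\begin{enumerate}
\item[(a)] $A'$ is a finite \'etale cover of $X$ and $A$ is a finite \'etale cover of $Y$, and
\item[(b)] $A'_\infty\cong A_\infty$ as groups over $S$.
\end{enumerate}
Moreover, every isomorphism $\wt X\to\wt Y$ is obtained, for suitable such data, by base changing an isomorphism as in \textup{(b)} to $\wt S$ and translating by an element of $A_\infty(\wt S)$.
\end{theorem}

We deduce this from a result about arbitrary surjections. A \emph{tower} is an inverse limit $Z=\varprojlim X_i$ of connected finite \'etale Galois covers of a smooth projective variety, of any dimension. A morphism from $Z$ to a variety is \emph{algebraic} if it factors through a morphism of varieties with source some $X_i$. We call a smooth projective variety $Y$ \emph{inflexible} if every surjective morphism from a tower to $Y$ is algebraic.

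\begin{theorem}\label{thm.descent}
Let $Y$ be a smooth projective variety over $C$.
\begin{enumerate}
\item If $T_Y$ is not pseudoeffective, then $Y$ is inflexible.
\item If $Y$ is not uniruled, then $Y$ is inflexible if and only if $T_Y$ has no non-zero numerically flat subbundle.
\item If $Y$ is not uniruled, then some finite \'etale cover of $Y$ is an abelian scheme over an inflexible variety.
\end{enumerate}
\end{theorem}

A few comments on the terms and hypotheses are in order.

\begin{remark}
\begin{enumerate}
\item[]
\item A vector bundle $E$ is pseudoeffective if $\mc{O}(1)$ is pseudoeffective on the bundle $\mbb{P}(E)$ of rank one quotients. It is numerically flat if $E$ and $E^\vee$ are nef. Abelian schemes of relative dimension zero are allowed.
\item For $S$ a point, condition (b) is analyzed in \cite{Heuer}. Over $\mbb{C}_p$ it says that the semistable reductions have the same toric rank and isogenous abelian parts. For $\dim S>0$ we do not analyze (b) further.
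\item Theorem \ref{thm.main} fails for uniruled varieties (Example \ref{ex.ruled}). The conjecture in \cite{Heuer} is also stated over fields of characteristic $p$, which we do not treat.
\end{enumerate}
\end{remark}

\begin{corollary}\label{cor.commensurable}
Let $Y$ be a smooth projective variety which is of general type, or is non-uniruled with a non-zero Chern number, or is a hypersurface of degree at least $3$ and dimension at least $2$. Then $Y$ is inflexible, and for $X$ smooth projective, every isomorphism $\wt X\to\wt Y$ is induced by an isomorphism between finite \'etale covers of $X$ and $Y$.
\end{corollary}

\begin{proof}
The total space of an abelian scheme of positive relative dimension is not of general type, and its Chern numbers vanish because its Chern classes come from the base. So in the first two cases Theorem \ref{thm.descent}(3) gives an inflexible finite \'etale cover of $Y$, and then $Y$ is inflexible by (2). In the third case $T_Y$ is not pseudoeffective by \cite{HLS}.

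Given $\wt X\cong \wt Y$, the map $\wt X\to Y$ therefore factors through a surjection $g\colon X'\to Y$, with $X'$ finite \'etale over $X$. The isomorphism is equivariant for $g_*\colon\pi_1(X')\to\pi_1(Y)$, so $g_*$ is injective. Its image is open because $g$ is surjective. Thus $X'=\wt Y/g_*\pi_1(X')$ is a finite \'etale cover of $Y$.
\end{proof}

\begin{corollary}\label{cor.curves}
Two smooth projective curves of genus at least $2$ over $C$ have isomorphic universal covers if and only if they are commensurable. For $g\geq2$, the isomorphism class of $\wt X$ is not constant on any non-empty open subset of $\mc{M}_g(C)$. In particular, \cite[Conjecture 1.8]{Heuer} is false.
\end{corollary}

\begin{proof}
The first claim is a case of Corollary \ref{cor.commensurable}. A curve commensurable with $Y$ is a quotient of one of the countably many finite \'etale covers of $Y$ by a subgroup of its finite automorphism group. So commensurability classes are countable, whereas non-empty open subsets of $\mc{M}_g(C)$ are uncountable.
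\end{proof}

Our starting point was the conjugate uniformization of Iovita--Morrow--Zaharescu \cite{IMZ}, as recast by Howe--Morrow--Wear \cite{HMW} and extended to all abeloid varieties by Nguyen-Dang--Shen--Zhao \cite{NSZ}. That uniformization describes points over $p$-adic fields, and \cite[\S7]{HMW} contrasts it with the geometric uniformization by the universal cover \cite{SW13,BGH,Heuer}. A lesson of \cite{HMW} is that the former belongs to the theory of $p$-divisible groups. Theorem \ref{thm.main} says that for non-uniruled varieties the flexibility of the latter also comes entirely from commutative groups. The closest earlier result is Heuer's classification of the morphisms between universal covers of abeloid varieties.

\subsection{The complex analogue}
Over $\mbb{C}$ all hyperbolic curves are covered by the disc, and surjections from the disc to a curve deform freely. Surjections between \emph{projective} varieties behave differently. By de Franchis' theorem they do not deform when the target is a hyperbolic curve. Hwang--Kebekus--Peternell \cite{HKP} showed more generally that when the target is not uniruled, all deformations come from an abelian variety acting on a finite \'etale cover of the target.

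That theorem is the model for Theorem \ref{thm.descent}, because a tower $Z$ is quasi-compact and in this respect resembles a projective variety more than a disc. Its deck group is profinite, so the translates of a map $f\colon Z\to Y$ by small deck transformations are small deformations of $f$. If $f$ does not deform, it must descend to finite level.

\subsection{Strategy of the proof}
We have no Hom scheme for maps out of $Z$, and the deck group need not have a Lie algebra. Instead, if $f$ is not algebraic, we rescale the differences between $f$ and its small translates. This gives a sequence of local sections of $f^*T_Y$ which glue up to errors tending to zero. We call this an \emph{asymptotic section}. An identity principle shows that it spans a well-defined non-zero algebraic subsheaf $F\subset T_Y$. A Liouville theorem then shows that $F$ is nef on moving curves. The preimage of an individual curve in $Z$ is hard to control, so we prove the Liouville theorem above the Gauss point of a family of curves, where it is insensitive to approximation.

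When $Y$ is not uniruled, known positivity theorems force $F$ to be numerically flat. Pereira--Touzet \cite{PT} attach to such an $F$ a meromorphic fibration in abelian varieties, and we improve this to an abelian scheme. The case of curves uses none of this birational geometry: it follows directly from Lemma \ref{lem.linearize} and Theorem \ref{thm.positivity}.

\subsection{Organization}
Section \ref{s.prelim} collects facts about functions on towers. Section \ref{s.asymptotic} introduces asymptotic sections and proves the identity principle, and Section \ref{s.positivity} proves the positivity statement. Section \ref{s.flat} is purely algebro-geometric. We prove the main theorems in Section \ref{s.proof} and comment on uniruled varieties in Section \ref{s.uniruled}.

\section{Preliminaries}\label{s.prelim}

In this section we fix a tower $Z=\varprojlim X_i$ with deck group $G$, and we compare functions on $Z$ with functions at finite level.

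\subsection{Towers}\label{ss.towers}
Passing from rigid spaces to diamonds preserves the topological space and the \'etale site \cite[Lemma 15.6]{Scholze}, and it is fully faithful on smooth rigid spaces \cite[Proposition 10.2.3]{SW20}. Together with GAGA, this shows that a map from $Z$ to a smooth projective variety is algebraic exactly when it is invariant under an open subgroup of $G$. We have $|Z|=\varprojlim|X_i|$. Quasi-compact separated \'etale maps to $Z$, and morphisms between them, come from finite level \cite[Lemma 11.22, Proposition 11.23]{Scholze}. For $U\to X_i$ \'etale we put $Z_U=Z\times_{X_i}U$. For $X$ smooth projective, $\mc{O}(\wt X)=C$ and $H^1(\wt X,\mc{O})=0$ \cite[\S4.3]{HeuerLine}.

Points are represented by maps from $\Spa(C',C'^+)$ with $C'$ algebraically closed. A point has \emph{rank one} if we can take $C'^+=\mc{O}_{C'}$. The rank one points of a rigid space form its Berkovich space. Functions, and hence maps to varieties and towers, are determined by their values at rank one geometric points. Suprema and uniform convergence always refer to rank one points.

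\begin{lemma}\label{lem.approx}
Let $U$ be an affinoid \'etale over $X_i$, let $h_1,\dots,h_m\in\mc{O}(Z_U)$, and let $\epsilon\in|C^\times|$. There are $j\geq i$, a finite \'etale surjection $U'\to X_j\times_{X_i}U$, and $g_1,\dots,g_m\in\mc{O}(U')$ such that $|h_l-g_l|\leq\epsilon$ on $Z_{U'}=Z\times_{X_j}U'$.
\end{lemma}

\begin{proof}
By \cite[Lemma 15.3]{Scholze}, $U$ has a cofiltered system of finite \'etale covers $U_\lambda$ such that the uniform completion of $\varinjlim\mc{O}(U_\lambda)$ is perfectoid. The same then holds for the system $X_j\times_{X_i}U_\lambda$, which is pro-finite-\'etale over the first. Its limit maps to $Z_U$, and functions from finite level are dense in its ring of functions.
\end{proof}

For $h\in\mc{O}(Z_U)$ and $u\in U$ of rank one, let $M_h(u)$ be the supremum of $|h|$ on the fiber of $Z_U$ above $u$.

\begin{corollary}\label{cor.charpoly}
For each $\epsilon\in|C^\times|$ there are $a_1,\dots,a_N\in\mc{O}(U)$ with
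\[ \max(M_h,\epsilon)=\max\bigl(|a_1|,|a_2|^{1/2},\dots,|a_N|^{1/N},\epsilon\bigr). \]
In particular, $M_h$ attains its supremum on the Shilov boundary of $U$.
\end{corollary}

\begin{proof}
Approximate $h$ by $g\in\mc{O}(U')$ as in Lemma \ref{lem.approx}, and note that $Z_{U'}$ surjects onto both $Z_U$ and $U'$. Take for $a_l$ the coefficients of the characteristic polynomial of $g$ over each component of $U$.
\end{proof}

\subsection{Divisorial points}\label{ss.divisorial}
A tuple of functions $z=(z_1,\dots,z_n)$ sends a point $x$, of any rank, to the Gauss point of the unit polydisc if and only if $|q(z(x))|=1$ for every polynomial $q$ of Gauss norm $1$. This condition is unchanged if we perturb the $z_l$ by functions bounded by $|p|$.

A rank one point $\eta$ of an $n$-dimensional variety $Y$ is \emph{divisorial} if the residue field of its completed residue field $\mc{H}(\eta)$ has transcendence degree $n$ over $k$. Equivalently, $\eta$ is a valuation on $C(Y)$ extending the Gauss valuation on $C(z_1,\dots,z_n)$ for some transcendence basis $z$. By Abhyankar's inequality, divisorial valuations remain divisorial under finite extensions and under restriction to subfields containing $C$.

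We will use the following standard form of Harnack's inequality.

\begin{lemma}\label{lem.harnack}
Let $W$ be a connected open subset of the Berkovich space of a smooth projective curve over a complete algebraically closed extension of $C$. Let $\zeta\in W$ have type $2$ and let $y\in W$ have type $1$ or $2$. There is $\theta>0$ such that $|a(y)|\leq|a(\zeta)|^\theta$ for all $a\in\mc{O}(W)$ with $|a|\leq1$.
\end{lemma}

\begin{proof}
If $y$ has type $1$, replace it by the boundary point of a small closed disc around it. Choose a connected affinoid $W_0\subset W$ whose interior contains an arc from $y$ to $\zeta$, and a skeleton $\Delta$ of $W_0$ whose vertices include $y$, $\zeta$, and $\partial W_0$. The arc lies in $\Delta$. For $a\neq0$, the function $\varphi=\log|a|$ is piecewise affine on $\Delta$. At each point outside $\partial W_0$, the sum of its outgoing slopes along $\Delta$ is the number of zeros of $a$ retracting to that point \cite[\S5]{BPR}. So $\varphi$ is convex on edges, and its value at a vertex $w\notin\partial W_0$ is at most the average of its values at the adjacent vertices, weighted by inverse edge lengths. As $\varphi\leq0$, we get $\varphi(w)\leq\theta_{w,w'}\varphi(w')$ for each adjacent vertex $w'$, with $\theta_{w,w'}>0$ independent of $a$. Now chain these inequalities along the arc.
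\end{proof}

\section{Asymptotic sections}\label{s.asymptotic}

In this section and the next, $Y\subset\mbb{P}^M$ is a smooth projective variety of dimension $n\geq1$ and $f\colon Z\to Y$ is a surjective morphism from a tower. Let $y_0,\dots,y_M$ be the homogeneous coordinates, let $Y_\alpha=\{y_\alpha\neq0\}$, and let $t_\alpha\colon Y_\alpha\to\mbb{A}^M$ be the standard embedding. Put
\[ V_\alpha^\circ=\{|y_\beta|\leq|y_\alpha|\text{ for all }\beta\},\qquad V_\alpha=\{|py_\beta|\leq|y_\alpha|\text{ for all }\beta\}. \]
The affinoids $V_\alpha^\circ$ cover $Y$, and $V_\alpha$ contains the closure of $V_\alpha^\circ$. We measure sections of a vector bundle $E$ above $V_\alpha$ by their \emph{coordinates}, that is, their pairings with a finite set of generators of $E^\vee(Y_\alpha)$.

\begin{definition}
An \emph{asymptotic section} $v$ of a vector bundle $E$ on $Y$ consists of uniformly bounded sequences $(v_{\alpha,\nu})_{\nu\geq1}$ of sections of $f^*E$ on $f^{-1}(V_\alpha)$, such that $v_{\alpha,\nu}-v_{\beta,\nu}\to0$ uniformly on $f^{-1}(V_\alpha\cap V_\beta)$. It is \emph{null} if each sequence tends to zero uniformly. It is \emph{null at} a rank one point $\eta\in Y$ if this holds on $f^{-1}(\eta)$.
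\end{definition}

A morphism of vector bundles carries asymptotic sections to asymptotic sections.

\begin{lemma}\label{lem.linearize}
If $f$ is not algebraic, then $T_Y$ has an asymptotic section that is not null.
\end{lemma}

\begin{proof}
Each $f^{-1}(V_\alpha)$ is quasi-compact and $G$ acts continuously. So for $g\in G$ close to $1$, the map $fg$ sends $f^{-1}(V_\alpha)$ into $Y_\alpha$, and
\[ \delta(g)=\max_\alpha\sup_{f^{-1}(V_\alpha)}|t_\alpha fg-t_\alpha f| \]
tends to $0$ as $g\to1$. No open subgroup fixes $f$, so there are $g_\nu$ with $0<\delta_\nu:=\delta(g_\nu)\to0$. Choose $c_\nu\in C$ with $\delta_\nu\leq|c_\nu|\leq2\delta_\nu$, and view
\[ w_{\alpha,\nu}=(t_\alpha fg_\nu-t_\alpha f)/c_\nu \]
as a section of the pullback of $T_{\mbb{A}^M}$. These sections are bounded by $1$, and for each $\nu$ one of them has norm at least $1/2$.

Taylor's formula, applied to equations for $Y_\alpha\subset\mbb{A}^M$, shows that the image of $w_{\alpha,\nu}$ in the normal bundle is $O(\delta_\nu)$. Split the normal sequence on the affine variety $Y_\alpha$ and let $v_{\alpha,\nu}$ be the tangential part of $w_{\alpha,\nu}$, so that $v_{\alpha,\nu}-w_{\alpha,\nu}=O(\delta_\nu)$. Taylor's formula for the change of coordinates from $t_\alpha$ to $t_\beta$ gives $v_{\alpha,\nu}-v_{\beta,\nu}=O(\delta_\nu)$ on overlaps.
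\end{proof}

\begin{proposition}[Identity principle]\label{prop.identity}
An asymptotic section that is null at one divisorial point $\eta\in Y$ is null.
\end{proposition}

\begin{proof}
We first find a non-empty open subset $W_0$ of some $X_j$ above which the given section $v$ tends to zero uniformly. Choose $z=(z_1,\dots,z_n)$ in $C(Y)$ sending $\eta$ to the Gauss point. Only finitely many points of $Y$ go to the Gauss point, and all have rank one. So $\eta$ has a neighborhood $V$, inside some $V_\alpha$, which contains none of the others and on which $z$ is regular and bounded by $1$. As $f$ is surjective, there is an affinoid open $U\subset X_i$ such that $Z_U$ lies in $f^{-1}(V)$ and meets $f^{-1}(\eta)$. Lemma \ref{lem.approx} gives $U'\to X_j$ and a map $g$ from $U'$ to the unit polydisc with $|zf-g|\leq|p|$ on $Z_{U'}$.

By \S\ref{ss.divisorial}, a point of $Z_{U'}$ maps to $\eta$ if and only if $g$ sends it to the Gauss point. In particular $g$ is dominant on canonical reductions, so it sends some Shilov point $\xi$ of $U'$ to the Gauss point \cite[Proposition 2.4.4]{Berkovich}. Shrink $U'$ to a formal open affinoid whose only Shilov point is $\xi$. The fiber of $Z_{U'}$ above $\xi$ maps to $\eta$, so $v$ tends to zero uniformly on $Z_{U'}$ by Corollary \ref{cor.charpoly}. We take $W_0$ to be the image of $U'$ in $X_j$.

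Increase $j$ so that $f^{-1}(V_\alpha^\circ)$ and $f^{-1}(V_\alpha)$ are the preimages of quasi-compact opens $W_\alpha^\circ$ and $W_\alpha$ of $X_j$. The map $|Z|\to|X_j|$ is open and surjective, so $W_\alpha$ contains the closure of $W_\alpha^\circ$. Hence every point of the Berkovich space of $X_j$ has an affinoid neighborhood contained in some $W_\alpha$. Call a rank one point of $X_j$ \emph{good} if $v$ tends to zero uniformly on the fiber above it. Each $W_\alpha$ is a finite union of affinoids, and each of these has finite Shilov boundary. By Corollary \ref{cor.charpoly}, it suffices to show that every rank one point $u$ is good.

Choose a complete algebraically closed $C'\supset\mc{H}(u)$ and a map $D\to X_{j,C'}$ from a smooth projective connected curve, passing through $u$ and through a $C'$-point of $W_0$. Call a Berkovich point of $D$ good if its image in $X_j$ is good. Let $W\subset D$ be a connected open subset mapping into an affinoid $U\subset W_\alpha$, and let $\zeta,y,\theta$ be as in Lemma \ref{lem.harnack}. Apply that lemma to the functions $a_l$ of Corollary \ref{cor.charpoly} and let $\epsilon\to0$. This gives
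\[ M_h(y)\leq M_h(\zeta)^\theta\qquad\text{for all }h\in\mc{O}(Z_U)\text{ with }|h|\leq1. \]
Take for $h$ the coordinates of $v_{\alpha,\nu}$, scaled by a fixed constant. We see that if $W$ has one good point of type $2$, then all its points of types $1$ and $2$ are good. Such sets $W$ cover the connected space $D$, type $2$ points are dense, and there are good type $2$ points above $W_0$. Therefore $u$ is good.
\end{proof}

\section{Positivity along test curves}\label{s.positivity}

In this section we show that a non-null asymptotic section forces a positivity property of an algebraic subsheaf.

\begin{definition}
A \emph{test curve} for $Y$ is a smooth projective connected curve $B$ over a finitely generated extension $K_0$ of $C$, together with a dominant $C$-morphism $e\colon B\to Y$ such that $K_0(B)$ is finite over $C(Y)$. Given a saturated subsheaf $F$ of a vector bundle $E$ on $Y$, let $F_B\subset e^*E$ be the subbundle whose generic fiber comes from $F$. We say that $F$ is \emph{nef along test curves} if, for every test curve, every line bundle quotient of $F_B$ has non-negative degree.
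\end{definition}

Thus a test curve is the generic member of an $(n-1)$-dimensional family of curves covering $Y$. When $n=1$, the curve $Y$ itself is a test curve.

For the next lemma, let $T\subset\mbb{A}^{n-1}$ be a dense Zariski open subset with coordinates $z=(z_1,\dots,z_{n-1})$, and let $\gamma\in T$ be the Gauss point. Let $\mc{B}\to T$ be a smooth projective family of curves, and let $e\colon\mc{B}\to Y$ be \'etale outside a divisor $\Sigma$. Put $Z'=Z\times_Y\mc{B}$, and let $P\subset|Z'|$ be the preimage of $\gamma$. Bars denote residue classes.

\begin{lemma}[Liouville theorem]\label{lem.liouville}
Let $Z'_\tau\subset Z'$ be finitely many quasi-compact opens covering $P$, and let $r\in|C^\times|$. Let $h_\tau\in\mc{O}(Z'_\tau)$ be functions that vanish above $\Sigma$ and satisfy $|h_\tau-h_{\tau'}|\leq|p|r$ on overlaps. Suppose $x\in P\cap Z'_\tau$ has rank one and $|h_\tau(x)|\geq r$. Then $|h_\tau(x)|=|c|$ for some $c\in C$, and $\overline{h_\tau(x)/c}$ is algebraic over $k(\overline z)$.
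\end{lemma}

\begin{proof}
Let $P_r\subset P$ be the locus where $|h_\tau|\geq r$. This locus does not depend on $\tau$, and on it neither do the absolute values and residue classes in question. So we drop $\tau$ from them.

The open set $\{|h_\tau|\geq r,\ |z|\leq1\}\subset Z'_\tau$ is quasi-compact and avoids $\Sigma$. It is therefore separated and \'etale over $Z$, and is a finite union of spaces $Z_U$ with $U$ affinoid and \'etale over some $X_i$. For each of these, Lemma \ref{lem.approx} gives an affinoid $U'$, a function $g$, and a tuple $z'$ on $U'$, with $|h_\tau-g|\leq|p|r$ and $|z-z'|\leq|p|$ on $Z_{U'}$. By \S\ref{ss.divisorial}, a point of $Z_{U'}$ lies over $P$ if and only if it lies over $z'^{-1}(\gamma)\subset U'$. This last space is an affinoid over $\mc{H}(\gamma)$, a field with the divisible value group $|C^\times|$.

Let $R_\mu$ run through the finitely many connected components of all these affinoids, and let $g_\mu$ be the corresponding invertible functions. Every point of $P_r$ corresponds, through some $Z_{U'}$, to a point of some $R_\mu$, and conversely. At corresponding points, $|h|=|g_\mu|$. By the maximum principle, the minimum $a_\mu$ and the maximum $b_\mu$ of $|g_\mu|$ on rank one points lie in $|C^\times|$, and $a_\mu\leq|g_\mu|\leq b_\mu$ at points of every rank. We claim:
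\begin{itemize}
\item[$(*)$] If $x\in P_r$ has rank one, $|h(x)|=|c|$, and $\overline{h(x)/c}$ is transcendental over $k(\overline z)$, then $a_\mu\leq|c|<b_\mu$ for some $\mu$.
\end{itemize}
Indeed, represent $x$ by a map from $\Spa(C',\mc{O}_{C'})$. The residue field of $C'$ has a valuation ring containing $k(\overline z)$ but not $\overline{h(x)/c}$. Let $C'^+\subset\mc{O}_{C'}$ be its preimage. Analytifications of varieties are partially proper, so $x$ extends to a map $\Spa(C',C'^+)\to Z'$. The closed point $x'$ still lies over $\gamma$, and $|h(x')|$ exceeds $|c|$ but is smaller than every element of $|C^\times|$ exceeding $|c|$. Thus $x'\in P_r$, and $(*)$ follows from $a_\mu\leq|h(x')|\leq b_\mu$.

Suppose $a_\mu<b_\mu$ for some $\mu$, and choose such a $\mu$ with $b_\mu=|c|$ maximal. The locus $|g_\mu|=|c|$ is a non-empty proper quasi-compact open subset of the connected space $R_\mu$, so it is not stable under specialization. Hence there is a point $x'\in P_r$ with $|h(x')|<|c|$ whose rank one generization $x$ has $|h(x)|=|c|$. Then $\overline{h(x)/c}$ is a non-zero non-unit in a valuation ring containing the field $k(\overline z)$, so it is transcendental over that field. Now $(*)$ contradicts the maximality of $b_\mu$.

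So $a_\mu=b_\mu$ for all $\mu$. This gives the first assertion, and $(*)$ gives the second.
\end{proof}

\begin{theorem}\label{thm.positivity}
If a vector bundle $E$ on $Y$ has an asymptotic section $v$ that is not null, then $E$ has a non-zero saturated subsheaf that is nef along test curves.
\end{theorem}

\begin{proof}
Put $K=C(Y)$ and fix a divisorial point $\eta$. Let $I\subset E^\vee_K$ be the $K$-subspace of rational sections $\lambda$ such that $\lambda(v)$ tends to zero uniformly on $f^{-1}(\eta)$. By Proposition \ref{prop.identity}, $I\neq E_K^\vee$. So its annihilator $F\subset E$ is a non-zero saturated subsheaf. A basis of $I$ defines a morphism $\ell\colon E\to E'$ to a sum of line bundles, with kernel $F$. By Proposition \ref{prop.identity} again, $\ell(v)$ is null.

Suppose there are a test curve $e\colon B\to Y$ and a line bundle quotient $F_B\to N$ of negative degree. Put $K'=K_0(B)$. Choose $\lambda'\in E^\vee_{K'}$ whose restriction to $F_{K'}$ spans the line $N^\vee_{K'}$. Consider pairs $(x,\iota)$, where $x\colon\Spa(C',\mc{O}_{C'})\to Z$ lies above $\eta$ and $\iota\colon K'\to C'$ extends the resulting embedding of $K$. We claim that
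\begin{equation}\label{eq.claim}
\iota(\lambda')(v_\nu(x))\longrightarrow0\quad\text{uniformly in }(x,\iota).
\end{equation}
Granting this and summing over $\iota$, we get $\Tr_{K'/K}(t\lambda')\in I$ for all $t\in K'$. Then $\lambda'\in I\otimes_KK'$, which is absurd because $\lambda'$ does not vanish on $F$.

To prove \eqref{eq.claim}, we may restrict to pairs inducing a fixed one of the finitely many extensions $\eta'$ of $\eta$ to $K'$. By \S\ref{ss.divisorial} there are $z_1,\dots,z_{n-1}\in K_0$ and $z_n\in K'$ of absolute value $1$ at $\eta'$ with algebraically independent residue classes. View $B$ as a curve over $C(z_1,\dots,z_{n-1})$ and spread it out to a family $\mc{B}\to T$ as above, shrinking $T$ whenever needed to spread out further data. Then $\eta'$ is a point of $\mc{B}$ above $\gamma$.

The image $\mc{I}$ of $e^*E'^\vee\to e^*E^\vee$ is a subsheaf of full rank of the annihilator $F_B^\perp$. Choose an effective divisor $\Sigma$ such that $e$ is \'etale outside $\Sigma$ and $F_B^\perp(-\Sigma)\subset\mc{I}$. As $N^\vee$ is ample, for large $m$ there is a non-zero section $\sigma$ with
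\[ \sigma,\ z_n\sigma\in H^0(B,N^{-m}(-\Sigma))\subset H^0(B,\Sym^m(F_B^\vee)(-\Sigma)). \]
On the members of a finite affine cover of $\mc{B}$, lift $\sigma$ to sections $\sigma_\beta$ of $\Sym^m(e^*E^\vee)(-\Sigma)$. By the choice of $\Sigma$, their differences lie in $\mc{I}\cdot\Sym^{m-1}(e^*E^\vee)$.

Cover the fiber of $\mc{B}$ above $\gamma$ by finitely many affinoid opens, each contained in the domain of some $\sigma_\beta$ and in some $e^{-1}(V_\alpha)$. Let $Z'_\tau$ be their preimages in $Z'$, and put
\[ h_{\tau,\nu}=\sigma_\beta(v_{\alpha,\nu})\in\mc{O}(Z'_\tau). \]
These functions vanish above $\Sigma$. Their differences on overlaps tend to zero uniformly, because $v$ is an asymptotic section and $\ell(v)$ is null. Define $h'_{\tau,\nu}$ in the same way from $z_n\sigma$. Generically $\sigma$ is the restriction of $s\lambda'^m$ for some $s\in K'^\times$. So, uniformly above $\eta'$,
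\[ h_\nu-s\lambda'(v_\nu)^m\to0\qquad\text{and}\qquad h'_\nu-z_nh_\nu\to0. \]

If \eqref{eq.claim} fails, then there are $r\in|C^\times|$ and, for infinitely many $\nu$, rank one points $x_\nu\in Z'$ above $\eta'$ with $|h_\nu(x_\nu)|\geq r$. For large such $\nu$, the ratio $h'_\nu(x_\nu)/h_\nu(x_\nu)$ has absolute value $1$ and residue class $\overline z_n$. Lemma \ref{lem.liouville} applies to both $h_\nu$ and $h'_\nu$, and shows that this residue class is algebraic over $k(\overline z_1,\dots,\overline z_{n-1})$. This contradicts the choice of $z_n$.
\end{proof}

\section{Flat subbundles and abelian schemes}\label{s.flat}

In this section we work out what the conclusion of Theorem \ref{thm.positivity} means for the tangent bundle. A vector bundle $F$ is \emph{almost nef} if no family of curves in $\mbb{P}(F)$ of negative $\mc{O}(1)$-degree dominates the base. Over $\mbb{C}$, this says that $F$ is nef on all curves not contained in some countable union of proper subvarieties.

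We use results stated over $\mbb{C}$. This is legitimate because the data descend to a countable algebraically closed field, and uniruledness, pseudoeffectivity, almost nefness, and numerical flatness are invariant under extension of algebraically closed fields. The existence of the covers and abelian schemes constructed below descends by spreading out and specializing.

\begin{proposition}\label{prop.flat}
Let $Y$ be smooth and projective, and let $F\subset T_Y$ be a non-zero saturated subsheaf that is nef along test curves. Then $T_Y$ is pseudoeffective. If $Y$ is not uniruled, then $F$ is a numerically flat subbundle.
\end{proposition}

\begin{proof}
Choose a resolution $\rho\colon Y'\to Y$, an isomorphism outside codimension $2$ in $Y$, on which $F$ extends to a subbundle $F'\subset\rho^*T_Y$. Then $F'$ is almost nef. Otherwise we could cut a dominating family of negative curves down to dimension $\dim Y-1$, and its normalized generic member would be a test curve with a negative quotient of $F_B$.

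By \cite{BDPP}, a line bundle of non-negative degree on every covering family of curves is pseudoeffective. So $F'$ is pseudoeffective. Equivalently \cite[\S2]{HP}, for $H'$ ample and every $c>0$ there are $i>cj>0$ with $H^0(Y',\Sym^iF'\otimes H'^j)\neq0$. Choosing $H$ ample on $Y$ with $\rho^*H-H'$ effective, we get the same property for $T_Y$.

Now suppose $Y$ is not uniruled, so that $K_Y$ is pseudoeffective \cite{BDPP}. Then every torsion-free quotient of $\Omega_Y$ has pseudoeffective determinant \cite{CP}, so $-c_1(F)$ is pseudoeffective. On the other hand, $F$ has non-negative degree on a very general complete intersection curve. Hence $c_1(F)$ is numerically trivial. By \cite[\S5]{LPT} (see also \cite[\S2]{PT}), a saturated subsheaf of $T_Y$ with this property is an integrable subbundle with torsion determinant. So we may take $Y'=Y$. Finally, an almost nef vector bundle with $c_1=0$ on a smooth projective variety is numerically flat \cite[Theorem 1.8]{HP}.
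\end{proof}

\begin{lemma}\label{lem.hodge}
Let $J\to V$ be an abelian scheme over a smooth complex variety, and let $\mbb{H}$ be the local system with fibers $H_1(J_v,\mbb{Q})$. Let $\mbb{F}\subset\mbb{H}_\mbb{C}$ be a sub-local system whose fibers lie in $\mbb{H}_v^{-1,0}=\Lie J_v$. Then the Zariski closures of the groups $\exp(\mbb{F}_v)$ are the fibers of an abelian subscheme $J'$. A normal subgroup $N\subset\pi_1(V)$ that acts trivially on $\mbb{F}$ acts trivially on the homology of the fibers of $J'$.
\end{lemma}

\begin{proof}
By \cite[\S\S4.1--4.2]{Deligne}, $\mbb{H}$ is semisimple and $R=\End(\mbb{H})$ carries a Hodge structure for which each map $R\to\End(\mbb{H}_v)$ is a morphism of Hodge structures. Let $\varepsilon\in R_\mbb{C}$ be a projector onto $\mbb{F}$. Let $R'\subset R$ be the smallest rational sub-Hodge structure with $\varepsilon\in R'_\mbb{C}$.

Suppose $H'\subset\mbb{H}_v$ is a sub-Hodge structure with $\mbb{F}_v\subset H'_\mbb{C}$. Then $\{r\in R:r\mbb{H}_v\subset H'\}$ is a sub-Hodge structure whose complexification contains $\varepsilon$, so $R'\mbb{H}_v\subset H'$. Thus $R'\mbb{H}_v$ is the smallest such $H'$, and it is the homology of the Zariski closure of $\exp(\mbb{F}_v)$. The sub-variation $R'\mbb{H}$ defines $J'$.

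The invariants $\mbb{H}^N$ form a sum of isotypic components, so they are the image of a central idempotent of $R$. The Deligne torus is connected and acts by algebra automorphisms, so this idempotent has type $(0,0)$. Hence $\mbb{H}_v^N$ is a sub-Hodge structure, and it contains $R'\mbb{H}_v$.
\end{proof}

\begin{proposition}\label{prop.scheme}
Let $Y$ be smooth, projective, and not uniruled, and let $F\subset T_Y$ be a numerically flat subbundle. Then $Y$ has a connected finite \'etale cover that is an abelian scheme $A\to S$ over a smooth projective variety, with the pullback of $F$ contained in $T_{A/S}$.
\end{proposition}

\begin{proof}
We work over $\mbb{C}$. The Chern classes of $F$ vanish, so Pereira--Touzet \cite[Corollary 2.5 and Theorem 3]{PT} give the following. The bundle $F$ comes from a unitary local system $\mbb{F}$. After replacing $Y$ by a finite \'etale cover, there are a dense Zariski open $U\subset Y$ and a smooth proper map $\Phi\colon U\to V$ whose fibers are abelian varieties, such that $F$ is tangent to the fibers and is a linear foliation on each. Thus $U$ is a torsor under an abelian scheme over $V$, whose homology we denote by $\mbb{H}$. On each fiber $F$ is trivial, and its holomorphic sections are flat because $\mbb{F}$ is unitary. So $\mbb{F}|_U$ descends to a local system $\mbb{F}_V$ of invariant vector fields. Fix an ample line bundle $H$ on $Y$.

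\emph{Step 1: an abelian scheme over $Y$.} The class $c_1(H)\in H^1(Y,\Omega_Y)$ maps to $H^1(Y,F^\vee)$, which is the $(0,1)$-part of $H^1(Y,\mbb{F}^\vee)$. Restricting this class to the fibers of $\Phi$ gives a map of local systems $\mbb{F}_V\to R^1\Phi_*\mbb{C}$, which is contraction with $c_1(H)$. Contraction with $c_1(H)$ is also a flat isomorphism $\mbb{H}_\mbb{C}\to R^1\Phi_*\mbb{C}$. So the inclusions $\mbb{F}_{V,v}\subset\mbb{H}_v^{-1,0}$ make $\mbb{F}_V$ a sub-local system of $\mbb{H}_\mbb{C}$.

Let $J'\to V$ be given by Lemma \ref{lem.hodge}. By that lemma, the kernel of $\pi_1(U)\to\pi_1(Y)$ acts trivially on the homology of $\Phi^*J'$. Over a smooth base in characteristic zero, a generically defined abelian scheme with unramified Tate module extends \cite[Corollaire 4.2]{Grothendieck}. So $\Phi^*J'$ extends to an abelian scheme $\pr\colon J\to Y$. The inclusion of $\mbb{F}$ in its homology extends over $Y$, and has type $(-1,0)$ by continuity. By Lemma \ref{lem.hodge} applied over $Y$, the group $\exp(F_y)$ is Zariski dense in $J_y$ for every $y\in Y$.

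\emph{Step 2: the action extends.} Write points of $J$ as $(u,y)$ with $u\in J_y$. The action of $J'$ on $U$ defines a rational map $a\colon J\dashrightarrow Y$, regular above $U$. We show that $a$ is a morphism.

On the topological universal cover of $Y$, flat sections of $F$ are bounded vector fields for the pullback of a Hermitian metric on $Y$, so they are complete. Their time one flows define a holomorphic map $(w,y)\mapsto\Psi(w,y)$ from the total space of $F$ to $Y$. Above $U$ we have $\pr^*\mbb{F}=a^*\mbb{F}$ and
\begin{equation}\label{eq.flow}
a(u+\exp w,y)=\Psi(w,a(u,y)).
\end{equation}
Let $D\to Y$ be a map from a smooth variety whose image meets $U$, and let $a_D\colon J_D\dashrightarrow Y$ be induced by $a$. If $a_D$ is regular on a small ball, then the identification $\pr^*\mbb{F}=a_D^*\mbb{F}$ extends over the ball. Formula \eqref{eq.flow} then shows that $a_D$ is regular on the translate of the ball by $\exp w$, for any local flat section $w$. By Step 1, the indeterminacy locus of $a_D$ is therefore a union of fibers of $J_D\to D$. If $D$ is a curve, this locus is empty, since it has codimension at least $2$.

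Let $((0,y),y')$ lie in the closure of the graph of $a$. Choose a smooth curve $D$ mapping to this closure, passing through this point, and meeting the part above $U$. The morphism $a_D$ restricts to $D\to Y$ on the zero section, so $y'=y$. By Zariski's main theorem, $a$ is regular at $(0,y)$. Taking $D=Y$ above, we conclude that $a$ is regular everywhere.

\emph{Step 3: a slice.} The isomorphism of abelian schemes $a^*J\cong\pr^*J$ above $U$ extends over the normal variety $J$. By density, $(u,y)\mapsto(-u,a(u,y))$ is an involution of $J$, and it exchanges $a$ and $\pr$. Put $L=a^*H$. The associated homomorphism $\phi_L\colon J\to J^\vee$ is an isogeny, since it is one above $U$. Let $\sigma\in J^\vee(Y)$ be the class of $L\otimes[-1]^*L^{-1}$, and let $S\subset Y$ be its zero scheme. Moving $y$ to $a(u,y)$ translates $L$ by $u$, so
\[ \sigma(a(u,y))=\sigma(y)+2\phi_L(u). \]
Thus $\pr\colon a^{-1}(S)\to Y$ is a torsor under the finite \'etale group $\ker(2\phi_L)$. Applying the involution, we see that $a\colon J_S=\pr^{-1}(S)\to Y$ is finite \'etale and surjective. In particular $J_S$ is smooth, hence so is $S$. Replace $S$ by a connected component and put $A=J_S$. The pullback of $F$ is tangent to the fibers of $A\to S$ above $U$, hence everywhere.
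\end{proof}

\begin{corollary}\label{cor.core}
Every non-uniruled smooth projective variety has a finite \'etale cover that is an abelian scheme $A\to S$, where $S$ is not uniruled and $T_S$ has no non-zero numerically flat subbundle.
\end{corollary}

\begin{proof}
Among the abelian schemes $A\to S$ that are connected finite \'etale covers of the given variety, choose one of maximal relative dimension. An abelian scheme over $\mbb{P}^1$ is constant, so $S$ is not uniruled. Suppose $T_S$ has a non-zero numerically flat subbundle. Apply Proposition \ref{prop.scheme} to a finite \'etale cover of $S$ trivializing $A[3]$. We get a further cover $S'$ that is an abelian scheme of positive relative dimension over some $S''$. A polarization of $A$ gives a map from $S'$ to a fine moduli space of abelian varieties. Over $\mbb{C}$ this moduli space is covered by bounded domains, so the map is constant on the fibers of $S'\to S''$. Hence $A_{S'}=A''\times_{S''}S'$ for an abelian scheme $A''\to S''$. This makes $A_{S'}$ an abelian scheme over $S''$ of larger relative dimension, a contradiction.
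\end{proof}

\section{Proofs of the main theorems}\label{s.proof}

In this section we assemble the pieces. We will use that, for an abelian scheme $A\to S$, the $p$-adic exponential identifies a neighborhood of the zero section of $\Lie A$ with a neighborhood of the zero section of $A$.

\subsection{Proof of Theorem \ref{thm.descent}}
If $Y$ is not inflexible, then Lemma \ref{lem.linearize} and Theorem \ref{thm.positivity} give a non-zero saturated subsheaf of $T_Y$ that is nef along test curves. So Proposition \ref{prop.flat} gives (1) and the ``if'' direction of (2). Corollary \ref{cor.core} then gives (3).

For the other direction of (2), let $F\subset T_Y$ be a non-zero numerically flat subbundle. A connected finite \'etale cover of an inflexible variety is inflexible, since sections of a finite \'etale cover over a tower come from finite level. So we may pass to such covers, and by Proposition \ref{prop.scheme} we may assume that $Y$ is an abelian scheme $A\to S$ with $F\subset T_{A/S}$. Let $F_0\subset\Lie A$ be the restriction of $F$ to the zero section. Its determinant is torsion \cite[\S5]{LPT}, hence trivial on $\wt S$.

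The relative Hodge--Tate sequence \cite[\S2.2]{CS} makes $\Lie A\otimes\mc{O}_{\wt S}(1)$ a subbundle of the trivial bundle $T_pA\otimes\mc{O}_{\wt S}$. So on $\wt S$, the bundle $F_0$ is a subbundle of a trivial bundle and has trivial determinant. Its Pl\"ucker coordinates lie in $\mc{O}(\wt S)=C$. Thus $F_0|_{\wt S}=W\otimes_C\mc{O}_{\wt S}$ for a non-zero finite-dimensional representation $W$ of $\pi_1(S)$.

Suppose some $w\in W$ is fixed by no open subgroup. Scale $w$ so that $\exp(w)\in A(\wt S)$ is defined and lies in the neighborhood above. If $\pi\colon\wt A\to A$ is the projection, then $\pi+\exp(w)\colon\wt A\to A$ is surjective. It is invariant under no open subgroup of $\pi_1(A)$, so it is not algebraic.

Otherwise we may replace $S$ by a finite \'etale cover so that $\pi_1(S)$ acts trivially on $W$. Then $Y$ has a non-zero vector field. As $Y$ is not uniruled, $A_0=\Aut^0(Y)$ is a non-zero abelian variety. Isogeny classes are countable and contain principally polarized varieties. So by \cite[Corollary 1.5]{Heuer} there is an abelian variety $A_1$ of the same dimension, not isogenous to $A_0$, with a surjection $\wt A_1\to A_0$. This surjection is not algebraic. Since $A_0$ acts faithfully on $Y$, neither is the surjection $\wt A_1\times Y\to A_0\times Y\to Y$. \qed

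\subsection{Proof of Theorem \ref{thm.main}}
Data as in (a) and (b) give an isomorphism $\wt X=A'_\infty\times_S\wt S\cong A_\infty\times_S\wt S=\wt Y$.

Conversely, fix an isomorphism and write $Z=\wt X=\wt Y$. We are free to replace $X$ and $Y$ by finite \'etale covers. By Theorem \ref{thm.descent}(3), we may assume $Y$ is an abelian scheme $A\to S$ with $S$ inflexible. Let $\pi\colon Z\to A$ and $q\colon Z\to\wt S$ be the projections, so that $q$ is an $A_\infty$-torsor. The surjection $\wt X=Z\to S$ is algebraic. After replacing $X$, it comes from a morphism $g\colon X\to S$. Then $\Gamma=\pi_1(X)$ acts on $Z$ over $S$.

\emph{Step 1: we may assume $\Gamma$ commutes with $A_\infty$.} Since $Z$ is quasi-compact, we can shrink $\Gamma$ so that, for all $\gamma\in\Gamma$, the map $\pi\gamma-\pi\colon Z\to A$ lands in a neighborhood of the zero section that embeds in $\Lie A$. A geometric fiber $Z_{\tilde s}$ of $q$ is isomorphic to the universal cover $A_{\infty,s}$ of an abelian variety. It has only constant functions, so $\pi\gamma-\pi$ is constant on it. Hence, for a point $z$ of $Z_{\tilde s}$, the two maps
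\[ a\mapsto\gamma(a+z)\qquad\text{and}\qquad a\mapsto a+\gamma z \]
on $A_{\infty,s}$ have the same composite with $\pi$. They agree at $0$ and their source is connected, so they are equal. Consequently $A_\infty$ acts on $X=Z/\Gamma$ over $S$.

\emph{Step 2: the fibers of $g$.} The map $q$ is equivariant for $g_*\colon\Gamma\to\pi_1(S)$, whose image is open because $g$ is surjective. Replace $S$ by the corresponding finite \'etale cover and $A$ by its pullback. Then $g_*$ is surjective; let $\Lambda$ be its kernel. For a geometric point $s$ we have $X_s=Z_{\tilde s}/\Lambda$ as diamonds. By Step 1, $\Lambda$ acts by translations, so $X_s$ is isomorphic to the group $A_{\infty,s}/\Lambda$.

It follows that $X_s$ is connected and that $\pi_1(X_s)$ maps isomorphically to the abelian group $\Lambda$. Also $X_s$ contains no rational curve, since such a curve would lift to $A_{\infty,s}$ and map non-trivially to $A_s$. If $X_s$ is smooth, then its group law is algebraic by \S\ref{ss.towers}, so it is an abelian variety.

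\emph{Step 3: $X$ becomes an abelian scheme.} This step is close to \cite[Theorem 6.3]{Kollar}. The generic fiber of $g$ is a torsor under an abelian variety, say of dimension $d$, with Tate module $\Lambda$. The Galois group of $C(S)$ acts on $\Lambda$ by conjugation, hence through $\Gamma/\Lambda=\pi_1(S)$. By \cite[Corollaire 4.2]{Grothendieck}, the abelian variety extends to an abelian scheme $J\to S$.

The torsor has finite order $N$. So there is a rational map $\psi\colon X\dashrightarrow J$ over $S$ which, on the geometric generic fiber, is $[N]$ up to translation. It is a morphism, because $X$ is smooth and the fibers of $J\to S$ contain no rational curves. The map $\psi_*$ induces the identity on $\pi_1(S)$ and multiplication by $N$ on $\Lambda$. Its image therefore has index $N^{2d}=\deg\psi$ in $\pi_1(J)$, and $\psi$ lifts to a birational morphism onto a finite \'etale cover of $J$. A birational morphism of smooth projective varieties is an isomorphism unless it contracts a rational curve \cite[Proposition 1.3]{KM}, and Step 2 excludes this. So $\psi$ is finite \'etale.

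Now base change along a connected component of the finite \'etale cover $\psi^{-1}(0)\to S$. Then $g$ is smooth and projective with a section and abelian fibers, so $X$ is an abelian scheme $A'\to S$ \cite[Theorem 6.14]{GIT}.

\emph{Step 4: the isomorphism.} Let $o\colon A_\infty\to A'$ be the orbit map of the zero section. On geometric fibers it is the quotient map $A_{\infty,s}\to A_{\infty,s}/\Lambda$. The group law of an abelian variety is determined by its origin, so $o$ is a homomorphism. Since $A_\infty$ is uniquely divisible, $o$ lifts to a homomorphism $o_\infty\colon A_\infty\to A'_\infty$ over $S$.

Write $Z=\wt X=A'_\infty\times_S\wt S$ over $\wt S$, and let $t\colon\wt S\to Z$ be the zero section in this presentation. The map $a\mapsto a+t$ is an isomorphism $A_\infty\times_S\wt S\to A'_\infty\times_S\wt S$ that lifts $o$ and preserves zero sections. The base change of $o_\infty$ also lifts $o$ and preserves zero sections. As the fibers are connected, the two maps coincide. So $o_\infty$ is an isomorphism, and the given map $\wt X\to\wt Y$ is $o_\infty^{-1}$ followed by translation by $t$, viewed in $A_\infty(\wt S)$. \qed

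\section{Uniruled varieties}\label{s.uniruled}

Corollary \ref{cor.commensurable} covers some uniruled varieties, such as cubic surfaces. In general, however, rational curves provide a second source of isomorphisms between universal covers.

\begin{example}\label{ex.ruled}
Let $B$ be a curve of genus at least $2$, and let $E$ be a non-split extension of $\mc{O}_B$ by itself. Since $H^1(\wt B,\mc{O})=0$, the surfaces $\mbb{P}(E)$ and $B\times\mbb{P}^1$ have the same universal cover $\wt B\times\mbb{P}^1$. They are not commensurable, because $E$ remains non-split on every finite cover of $B$. Moreover, no finite \'etale cover of $B\times\mbb{P}^1$ is an abelian scheme of positive relative dimension. So the conclusion of Theorem \ref{thm.main} fails for this pair.
\end{example}

\begin{question}
The isomorphisms in Theorem \ref{thm.main} and Example \ref{ex.ruled} both arise by twisting along the fibers of a fibration in homogeneous varieties. Is this typical? More precisely, given any isomorphism $\wt X\cong\wt Y$, do suitable finite \'etale covers of $X$ and $Y$ admit compatible rational fibrations over a common base, whose general fibers have a dense orbit under their automorphism groups?
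\end{question}

\begin{thebibliography}{99}

\bibitem{BPR} M.~Baker, S.~Payne, and J.~Rabinoff.
On the structure of non-Archimedean analytic curves.
In \emph{Tropical and non-Archimedean geometry}, Contemp. Math. 605. Amer. Math. Soc., 2013.

\bibitem{Berkovich} V.~Berkovich.
\emph{Spectral theory and analytic geometry over non-Archimedean fields}.
Amer. Math. Soc., 1990.

\bibitem{BGH} C.~Blakestad, D.~Gvirtz-Chen, B.~Heuer, D.~Shchedrina, K.~Shimizu, P.~Wear, and Z.~Yao.
Perfectoid covers of abelian varieties. arXiv:1804.04455.

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell.
The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.
\emph{J. Algebraic Geom.}, 22, 2013.

\bibitem{CP} F.~Campana and M.~P\u{a}un.
Foliations with positive slopes and birational stability of orbifold cotangent bundles.
\emph{Publ. Math. IH\'ES}, 129, 2019.

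\bibitem{CS} A.~Caraiani and P.~Scholze.
On the generic part of the cohomology of compact unitary Shimura varieties.
\emph{Ann. of Math. (2)}, 186, 2017.

\bibitem{Deligne} P.~Deligne.
Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES}, 40, 1971.

\bibitem{Grothendieck} A.~Grothendieck.
Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens.
\emph{Invent. Math.}, 2, 1966.

\bibitem{Heuer} B.~Heuer.
Pro-\'etale uniformisation of abelian varieties. arXiv:2105.12604.

\bibitem{HeuerLine} B.~Heuer.
Line bundles on rigid spaces in the $v$-topology.
\emph{Forum Math. Sigma}, 10, 2022.

\bibitem{HLS} A.~H\"oring, J.~Liu, and F.~Shao.
Examples of Fano manifolds with non-pseudoeffective tangent bundle.
\emph{J. Lond. Math. Soc.}, 106, 2022.

\bibitem{HP} A.~H\"oring and T.~Peternell.
Algebraic integrability of foliations with numerically trivial canonical bundle.
\emph{Invent. Math.}, 216, 2019. Numbering as in arXiv:1710.06183.

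\bibitem{HMW} S.~Howe, J.~S.~Morrow, and P.~Wear.
The conjugate uniformization via 1-motives. arXiv:2208.10551.

\bibitem{HKP} J.-M.~Hwang, S.~Kebekus, and T.~Peternell.
Holomorphic maps onto varieties of non-negative Kodaira dimension.
\emph{J. Algebraic Geom.}, 15, 2006.

\bibitem{IMZ} A.~Iovita, J.~S.~Morrow, and A.~Zaharescu.
On $p$-adic uniformization of abelian varieties with good reduction.
\emph{Compos. Math.}, 158, 2022.

\bibitem{Kollar} J.~Koll\'ar.
Shafarevich maps and plurigenera of algebraic varieties.
\emph{Invent. Math.}, 113, 1993.

\bibitem{KM} J.~Koll\'ar and S.~Mori.
\emph{Birational geometry of algebraic varieties}. Cambridge Univ. Press, 1998.

\bibitem{LPT} F.~Loray, J.~V.~Pereira, and F.~Touzet.
Singular foliations with trivial canonical class.
\emph{Invent. Math.}, 213, 2018.

\bibitem{GIT} D.~Mumford, J.~Fogarty, and F.~Kirwan.
\emph{Geometric invariant theory}. Third edition, Springer, 1994.

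\bibitem{NSZ} K.-H.~Nguyen-Dang, X.~Shen, and H.~Zhao.
Rigid analytic 1-motives and conjugate uniformization of abeloid varieties. arXiv:2608.25424.

\bibitem{PT} J.~V.~Pereira and F.~Touzet.
Foliations with vanishing Chern classes.
\emph{Bull. Braz. Math. Soc.}, 44, 2013. Numbering as in arXiv:1210.5916.

\bibitem{Scholze} P.~Scholze.
\'Etale cohomology of diamonds. arXiv:1709.07343.

\bibitem{SW13} P.~Scholze and J.~Weinstein.
Moduli of $p$-divisible groups. \emph{Camb. J. Math.}, 1, 2013.

\bibitem{SW20} P.~Scholze and J.~Weinstein.
\emph{Berkeley lectures on $p$-adic geometry}. Princeton Univ. Press, 2020.

\end{thebibliography}

\end{document}
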